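\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bT{\mathbb{T}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}

\begin{document}

\title[Parabolic systems under rough transport noise]{Schauder regularity for parabolic systems with measurable coefficients under rough transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider linear parabolic systems in divergence, nondivergence, or double divergence form whose coefficients are merely measurable in $(t,x)$. A fractional transport noise of Hurst index $H<1/2$ and of any nonzero intensity removes all their singularities with probability one. In divergence form every weak solution is of class $C^s$ in $x$ for all $s<1/(2H)$, and this exponent is sharp. This answers, for linear systems and fractional noise, a question of Beck and Flandoli. Moreover, almost every continuous path makes all weak solutions of all time-independent systems smooth in $x$.
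\end{abstract}

\maketitle

\section{Introduction}

We study the regularity of solutions to parabolic systems perturbed by a transport noise:
\begin{equation}\label{spde}
dv=\cL_Av\,dt-D_iv\circ dw^i_t,\qquad
\cL_Av=\sum_{|\alpha|=j,\ |\beta|=m}D^\alpha\big(A_{\alpha\beta}(t,x)D^\beta v\big).
\end{equation}
Here $x\in\bR^d$, $v$ takes values in $\bC^n$, $w$ is a continuous path in $\bR^d$, and $j+m=2$. The cases $j=0,1,2$ are the nondivergence, divergence, and double divergence forms. As usual, \eqref{spde} means that $u(t,x)=v(t,x+w_t)$ satisfies
\begin{equation}\label{main}
u_t=\cL_{A^w}u,\qquad A^w(t,x):=A(t,x+w_t).
\end{equation}
The functions $u$ and $v$ have the same regularity in $x$. The $n\times n$ matrices $A_{\alpha\beta}$ are only assumed to be Borel measurable, bounded, and elliptic in the sense of Legendre and Hadamard: for some $\mu\in(0,1]$ and all $(t,x)$, $\xi\in\bR^d$, $\eta\in\bC^n$,
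\begin{equation}\label{ell}
|A_{\alpha\beta}|\le\mu^{-1},\qquad
\operatorname{Re}\sum\xi^{\alpha+\beta}\langle A_{\alpha\beta}\eta,\eta\rangle\ge\mu|\xi|^2|\eta|^2 .
\end{equation}

Without noise, these assumptions give very little regularity. De Giorgi \cite{DG} found unbounded solutions of divergence form systems. Star\'a and John \cite{SJ} for $d\ge3$, and Mooney \cite{Mo} for $d=2$, constructed solutions that become singular in finite time. Even for a scalar equation the gradient may be unbounded \cite{Me}, and solutions below the energy class may themselves be unbounded \cite{Se}. In nondivergence form the H\"older exponent can be arbitrarily small \cite{Sa}, and different smooth approximations of the coefficients can lead to different solutions \cite{Na}. For systems, \eqref{ell} does not even imply G\aa rding's inequality \cite{Zh}.

Beck and Flandoli \cite{BF} asked whether noise can prevent singularities of the Star\'a--John type. Working with Brownian noise, they extended a regularity theorem of Kalita, which requires a Cordes type condition, to stochastic systems. Outside that class they showed for a linear system that the \emph{expectation} of the solution is regular, and left open whether noise can regularize the solution itself.

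Regularization by noise is well understood for first order equations and lower order terms. Flandoli, Gubinelli, and Priola \cite{FGP} treated the transport equation. Catellier and Gubinelli \cite{CG} showed that the time average of a rough vector field along an irregular path is much more regular than the field, and used Young integration to solve the corresponding ODEs; see also \cite{GG1,GG2,HP}. This method was applied to singular potentials in the $p$-Laplace evolution in \cite{BW}, and to weak existence for SDEs with singular diffusion coefficients in \cite{BH}. A different mechanism, which needs noise of large intensity, delays blow-up with high probability for semilinear equations \cite{FGL}. We know of no earlier result in which noise yields Schauder estimates for measurable leading coefficients.

In this paper we take $w=\sigma B^H$, where $B^H$ is a fractional Brownian motion of Hurst index $H<1/2$ and $\sigma\ne0$ is arbitrary. We prove that almost surely every weak solution satisfies
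\[
D^mu\in L_{\infty,\mathrm{loc}}\,C^\rho_{\mathrm{loc}}\qquad\text{for all }\rho<\frac1{2H}-1 .
\]
Thus none of the singularities above survives, and the solution is as regular as if the coefficients were of class $C^\rho$ in $x$. We also show that the periodic Cauchy problem is well posed, and that the exponent is sharp already for a scalar equation on the line. The restriction $H<1/2$ is necessary for $D^mu$ to be H\"older continuous. We do not address the continuity of $u$ itself under Brownian noise, nor coefficients that depend on the solution.

The main difficulty is that the rough term is the principal part, so there is no smooth operator to perturb from. At spatial frequency $M$ we use instead the operator whose coefficients are $A^w$ mollified at the scale $M^{\delta-1}$. It is elliptic and almost constant in $x$ at the scale $1/M$, and its roughness in $t$ is harmless, as in \cite{Kr}. The rest of $A^w$ is not small, but its averages over time intervals of length $M^{-2}$ are. We exploit this by combining the averaging idea of \cite{CG,GG1} with Young's estimate \cite{Yo} and Bony's decomposition \cite{Bo}. The result is a fixed small gain, which we iterate first in integrability and then in differentiability.

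Section \ref{sec2} contains the notation and Section \ref{sec3} the statements. Products with an oscillating coefficient are estimated in Section \ref{sec4}, and the equation at one frequency in Section \ref{sec5}. The iteration is carried out in Section \ref{sec6}. In Section \ref{sec7} we prove the averaging estimates and complete the proofs of the positive results. Section \ref{sec8} is about sharpness.

\section{Notation and definitions}\label{sec2}

The symbol $D$ refers to derivatives in $x$, and $D^mu$ is the collection of derivatives of order $m$. A \emph{weak solution} of $u_t=\cL_Au$ in an open set $\cU\subset\bR^{d+1}$ is a distributional solution with $D^\beta u\in L_{1,\mathrm{loc}}(\cU)$ for $|\beta|\le m$.

Fix $T\in\bR$ and let $\cH_T=(-\infty,T)\times\bR^d$. For $1\le p\le\infty$ we write $\|\cdot\|_p$ for the norm in $L_p(\cH_T)$. All the definitions and lemmas of Sections \ref{sec2}, \ref{sec4}, and \ref{sec5} apply without change to functions that are $2\pi$-periodic in $x$, with norms taken over $(-\infty,T)\times\bT^d$.

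The letters $K,L,M,N$ denote numbers in $\{1,2,4,\dots\}$. Fix $\varphi\in C_0^\infty(\bR^d)$ with $\varphi=1$ for $|\xi|\le1$ and $\varphi=0$ for $|\xi|\ge2$. Let $P_{\le N}$ be the Fourier multiplier in $x$ with symbol $\varphi(\xi/N)$. Put $\Delta_1=P_{\le1}$, $\Delta_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$, and $f_N=\Delta_Nf$. By the \emph{spectrum} of a function we mean the support of its Fourier transform in $x$. We use Bernstein's inequalities without further mention.

For $h>0$ let
\[
\tau_hf(t,x)=f(t-h,x),\qquad S_hf=\frac1h\int_0^h\tau_rf\,dr .
\]
Both operators are contractions on $L_p(\cH_T)$. Given $\gamma\in(1/2,1)$, define for $f\in L_p(\cH_T)$
\begin{align*}
|f|^+_{L,p}&=\|f\|_p+\sup_{0<h\le L^{-2}}(L^2h)^{-\gamma}\|f-\tau_hf\|_p,\\
|f|^-_{L,p}&=\sup_{0<h\le L^{-2}}(L^2h)^{1-\gamma}\|S_hf\|_p .
\end{align*}
These norms measure regularity in $t$ of orders $\gamma$ and $\gamma-1$, with $L^{-2}$ as the unit of time. Clearly
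\begin{equation}\label{triv}
|f|^-_{L,p}\le\|f\|_p,\qquad |f|^+_{L,p}\le\|f\|_p+L^{-2}\|f_t\|_p .
\end{equation}
Dividing an interval into equal parts with lengths in $[L^{-2}/2,L^{-2}]$, we see that
\begin{equation}\label{long}
\|S_hf\|_p\le2|f|^-_{L,p}\qquad\text{for }h\ge L^{-2}.
\end{equation}
From the definitions, \eqref{long}, and $2-2\gamma<1$, we get for $K\le L$
\begin{equation}\label{units}
|f|^+_{L,p}\le|f|^+_{K,p},\qquad
|f|^-_{L,p}\le\frac LK|f|^-_{K,p},\qquad
|f|^-_{K,p}\le2|f|^-_{L,p}.
\end{equation}
For $s\ge0$ the spaces $X^s_p$ and $\cX^s_p$ are given by the norms
\[
\|f\|_{X^s_p}=\|f\|_p+\sup_NN^s|f_N|^+_{N,p},\qquad
\|u\|_{\cX^s_p}=\sum_{|\beta|\le m}\|D^\beta u\|_{X^s_p}.
\]
If $u\in\cX^s_p$, then $D^\beta u\in X_p^{s+m-|\beta|}$ for $|\beta|\le m$. If $s>0$ is not an integer, then $X^s_\infty\subset L_\infty((-\infty,T);C^s(\bR^d))$, where $C^s$ is the usual H\"older space. For $s>0$ the elements of $X^s_\infty$ are also H\"older continuous in $t$, since
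\[
\|f-\tau_hf\|_\infty\le2\|f\|_{X^s_\infty}\sum_NN^{-s}\min\{1,(N^2h)^\gamma\}.
\]

The constants $C,c>0$ may change from line to line. They never depend on the dyadic parameters, and in Sections \ref{sec4} and \ref{sec5} they do not depend on $T$.

\section{Main results}\label{sec3}

Throughout, $A$ is nonrandom and satisfies \eqref{ell}, and $j\in\{0,1,2\}$. We denote by $B^H$ a $d$-dimensional fractional Brownian motion, and we set
\[
\kappa=\frac1{2H}-1 .
\]

\begin{theorem}[Interior regularity]\label{thm1}
Let $0<H<1/2$, $\sigma\ne0$, and $w=\sigma B^H$. With probability one the following holds. For every open set $\cU\subset(0,\infty)\times\bR^d$ and every weak solution $u$ of \eqref{main} in $\cU$, the functions $D^\beta u$, $|\beta|\le m$, are locally H\"older continuous in $(t,x)$. Moreover, for any open cylinders $I\times B\Subset Q\Subset\cU$ and any noninteger $\rho\in(0,\kappa)$,
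\begin{equation}\label{est}
\sup_{t\in I}\|u(t,\cdot)\|_{C^{m+\rho}(B)}\le C\sum_{|\beta|\le m}\|D^\beta u\|_{L_1(Q)},
\end{equation}
where $C$ is a finite random constant independent of $u$.
\end{theorem}

The exceptional event has to depend on $A$, because the coefficients $\bar A(t,x-w_t)$ cancel the effect of a given path. For time-independent coefficients, one path can serve for all systems at once.

\begin{theorem}[One path for all autonomous systems]\label{thm2}
Let $w\in C([0,T];\bR^d)$ and $r>1+d/2$. Suppose that
\begin{equation}\label{irr}
\Big|\int_s^te^{i\xi\cdot w_{t'}}\,dt'\Big|\le C|t-s|^{1/2}|\xi|^{-r}
\qquad\text{for }0\le s<t\le T,\ |\xi|\ge1 .
\end{equation}
Then for every $A=A(x)$ satisfying \eqref{ell}, the conclusions of Theorem \ref{thm1} hold in $(0,T)\times\bR^d$ with $r-1-d/2$ in place of $\kappa$.
\end{theorem}

\begin{remark}
Galeati and Gubinelli \cite{GG2} proved that almost every $w\in C([0,T];\bR^d)$, in the sense of prevalence, satisfies \eqref{irr} for all $r<\infty$. For such a path, all weak solutions of \eqref{main}, for all $A=A(x)$ satisfying \eqref{ell}, are infinitely differentiable in $x$.
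\end{remark}

Next let $A$ be $2\pi$-periodic in $x$ and let $u_0\in C^\infty(\bT^d)$. We say that $u$ \emph{solves the Cauchy problem} on $(0,T)$ if $D^\beta u\in L_1((0,T)\times\bT^d)$ for $|\beta|\le m$, and $v=1_{t>0}(u-u_0)$ satisfies, in the sense of distributions,
\begin{equation}\label{cauchy}
v_t=\cL_{A^w}v+1_{t>0}\cL_{A^w}u_0\qquad\text{in }\cH_T .
\end{equation}

\begin{theorem}[Well-posedness]\label{thm3}
Let $w$ be as in Theorem \ref{thm1} and let $A$ be periodic in $x$. With probability one, for all $T>0$ and $u_0\in C^\infty(\bT^d)$ the Cauchy problem has exactly one solution. It belongs to $L_\infty((0,T);C^{m+\rho}(\bT^d))$ for all $\rho\in(0,\kappa)$, and it is the uniform limit of the solutions obtained by mollifying $A$ in $x$.
\end{theorem}

In the last theorem $d=n=1$. Then $U=D^mu$ satisfies $U_t=(A^wU)_{xx}$ for each of the three values of $j$.

\begin{theorem}[Sharpness]\label{thm4}
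Let $0<H<1$, $\sigma\ne0$, $w=\sigma B^H$, and
\[
A(x)=1+\frac14\sum_{k\ge1}k^{-2}\cos(4^kx).
\]
With probability one there are no open interval $I\subset(0,\infty)$ and exponent $s>\max\{\kappa,0\}$ for which $U_t=(A^wU)_{xx}$ has a solution $U\in L_\infty(I;C^s(\bT))$ with nonzero mean.
\end{theorem}

\begin{remark}
For $H<1/2$, Theorem \ref{thm3} with $j=2$ provides a solution $U$ with $U(0,\cdot)=1$, whose mean is $1$. The function $u=x^2/2+\int_0^tA^wU\,dt'$ satisfies $u_{xx}=U$ and solves \eqref{main} with $j=0$, and $u_x$ solves it with $j=1$. Hence the number $\kappa$ in Theorem \ref{thm1} cannot be increased for any $j$.
\end{remark}

Theorems \ref{thm1}--\ref{thm3} rest on a deterministic statement about coefficients whose high frequencies have small time averages.

\begin{assumption}[$\gamma,\rho,E$]\label{ass}
We have $\gamma\in(1/2,1)$ and $\rho>0$. The coefficients $A$ satisfy \eqref{ell} in $\cH_T$, and
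\[
|A_K|^-_{K,\infty}\le EK^{-\rho}\qquad\text{for all }K .
\]
\end{assumption}

\begin{theorem}\label{thm5}
Suppose that Assumption \ref{ass} holds. Let $Q=(t_0,T)\times B$, where $B$ is a ball, and let $u$ be a weak solution of $u_t=\cL_Au$ in $Q$ with $D^\beta u\in L_1(Q)$ for $|\beta|\le m$. Then for every $\chi\in C_0^\infty((t_0,T]\times B)$,
\[
\|\chi u\|_{\cX^\rho_\infty}\le C\sum_{|\beta|\le m}\|D^\beta u\|_{L_1(Q)},
\]
where $C=C(d,n,\mu,\gamma,\rho,E,\chi,Q)$.
\end{theorem}

No smallness of $E$ is required.

\section{Products with an oscillating coefficient}\label{sec4}

In this section and the next two, Assumption \ref{ass} is in force, and $1\le p\le\infty$. We set
\[
\delta=\frac{\rho}{3+2\rho},\qquad s^*=\min\{\rho,s+\delta\}\quad\text{for }s\ge0 .
\]
Thus $0<\delta<\min\{\rho,1/2\}$ and
\begin{equation}\label{delta}
1-(1-2\delta)(1+\rho)=-\delta .
\end{equation}

We begin with the form of Young's estimate \cite{Yo} that we need. This is where $\gamma>1/2$ is essential.

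\begin{lemma}\label{young}
If $f\in L_\infty$ and $g\in L_p$, then $|fg|^-_{L,p}\le C(\gamma)\,|f|^-_{L,\infty}\,|g|^+_{L,p}$.
\end{lemma}

\begin{proof}
We may assume that $|f|^-_{L,\infty}=|g|^+_{L,p}=1$. For $h\le L^{-2}$ put $\Gamma_h=S_h(fg)-S_hf\,S_hg$. Since $S_h=\frac12(1+\tau_{h/2})S_{h/2}$, we have
\[
\Gamma_h=\tfrac12(1+\tau_{h/2})\Gamma_{h/2}
+\tfrac14\big[(1-\tau_{h/2})S_{h/2}f\big]\big[S_{h/2}(1-\tau_{h/2})g\big].
\]
Hence $\|\Gamma_h\|_p\le\|\Gamma_{h/2}\|_p+(L^2h)^{2\gamma-1}$. On the other hand,
\[
\|\Gamma_h\|_p=\Big\|\frac1h\int_0^h\tau_rf\,(\tau_rg-S_hg)\,dr\Big\|_p\le2\|f\|_\infty(L^2h)^\gamma,
\]
which tends to zero with $h$. Summing a geometric series, we get $\|\Gamma_h\|_p\le C$. It remains to note that $\|S_hf\,S_hg\|_p\le(L^2h)^{\gamma-1}$.
\end{proof}

Fix a Schwartz function $\psi\ge0$ with integral one and spectrum in the unit ball. For a given $M$, let $a=a^{(M)}$ be the convolution of $A$ in $x$ with $M^{d(1-\delta)}\psi(M^{1-\delta}x)$. Because $\psi\ge0$, the coefficients $a$ satisfy \eqref{ell}. In addition,
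\begin{equation}\label{a}
\|D^ka\|_\infty\le C_kM^{k(1-\delta)} .
\end{equation}
We only use $a$ when $M\ge M_0$, where $M_0^\delta\ge16$. Then its spectrum lies in $\{|\xi|\le M/8\}$.

\begin{proposition}\label{prod}
Let $s\ge0$ and $V\in X^s_p$. Then for $M\ge M_0$,
\begin{equation}\label{prod1}
\big|\Delta_M(A_{\alpha\beta}V)-a_{\alpha\beta}V_M\big|^-_{M,p}\le CM^{-s^*}\|V\|_{X^s_p}.
\end{equation}
In particular,
\begin{equation}\label{prod2}
\big|\Delta_M(A_{\alpha\beta}V)\big|^-_{M,p}\le CM^{-\min\{\rho,s\}}\|V\|_{X^s_p}.
\end{equation}
\end{proposition}

\begin{proof}
We drop the indices $\alpha,\beta$ and assume that $\|V\|_{X^s_p}=1$. Let $K_1$ be the dyadic number with $M^{1-2\delta}/2<K_1\le M^{1-2\delta}$. Put
\[
b=A-a,\qquad b'=P_{\le K_1}b,\qquad b''=b-b' .
\]
Then
\[
\Delta_M(AV)-aV_M=[\Delta_M,a]V+\Delta_M(b'V)+\Delta_M(b''V)=:J_1+J_2+J_3 .
\]

\emph{Estimate of $J_1$ and $J_2$.} The spectra of $a$ and $b'$ lie in $\{|\xi|\le M/8\}$. In these two terms we can therefore replace $V$ by $\sum_{M/4\le N\le4M}V_N$, whose $L_p$ norm is at most $CM^{-s}$. The kernel of $\Delta_M$ has first absolute moment $CM^{-1}$, so by \eqref{a}
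\[
\|J_1\|_p\le CM^{-1}\|Da\|_\infty M^{-s}\le CM^{-s-\delta}.
\]
The function $b'$ is the difference between $P_{\le K_1}A$ and its mollification at the scale $M^{\delta-1}$. Hence $\|b'\|_\infty\le CK_1M^{\delta-1}\le CM^{-\delta}$, and $\|J_2\|_p\le CM^{-s-\delta}$.

\emph{Estimate of $J_3$.} As $L\to\infty$, the product $(P_{\le L}b-b')P_{\le L}V$ converges to $b''V$ in $L_p$ if $p<\infty$, and boundedly almost everywhere if $p=\infty$. Thus it suffices to add up the norms of $\Delta_M(b_KV_N)$ over $K>K_1$ and $N\ge1$.

Let $L=\max\{K,N\}$. Comparing spectra, we see that $\Delta_M(b_KV_N)=0$ unless $L\ge M/8$, and that for $K<N/8$ it also vanishes unless $N\le8M$. Since mollification in $x$ commutes with $\Delta_K$ and $S_h$, we have $|b_K|^-_{K,\infty}\le2EK^{-\rho}$. By \eqref{units} and Lemma \ref{young}, for $L\ge M/8$,
\[
|\Delta_M(b_KV_N)|^-_{M,p}\le C|b_KV_N|^-_{L,p}
\le C|b_K|^-_{L,\infty}|V_N|^+_{L,p}\le C\frac LK\,K^{-\rho}N^{-s}.
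\]
The terms with $K<N/8$ have $M/8\le N\le8M$. By \eqref{delta}, their sum is at most
\[
CM^{1-s}K_1^{-1-\rho}\le CM^{-s-\delta}.
\]
The other terms have $L\le8K$ and $K\ge M/64$. Their sum is at most
\[
C\sum_{K\ge M/64}K^{-\rho}\sum_{N\le8K}N^{-s}.
\]
This is bounded by $CM^{-\rho}$ if $s>0$, and by $CM^{-\rho}\log M\le CM^{-\delta}$ if $s=0$.

Together with \eqref{triv}, these estimates give \eqref{prod1}. Inequality \eqref{prod2} follows because $\|aV_M\|_p\le CM^{-s}$.
\end{proof}

\section{Linear estimates}\label{sec5}

We abbreviate $\sum a_{\alpha\beta}D^{\alpha+\beta}v$ by $aD^2v$, where $a=a^{(M)}$.

\begin{lemma}\label{lin}
If $M_0$ is large enough, the following holds for $M\ge M_0$. Let $v,G\in L_p$ have spectra in $\{M/4\le|\xi|\le4M\}$ and vanish for large negative $t$. If $v_t=aD^2v+G$, then
\[
|v|^+_{M,p}\le CM^{-2}|G|^-_{M,p}.
\]
\end{lemma}

\begin{proof}
Assume that $|G|^-_{M,p}\le M^2$. We first remove the oscillating right-hand side. The function
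\[
z=\int_0^\infty e^{-M^2r}\tau_rG\,dr=M^2\int_0^\infty e^{-M^2r}\,rS_rG\,dr
\]
satisfies $z_t=G-M^2z$. By \eqref{long}, $\|rS_rG\|_p\le(M^2r)^\gamma+2M^2r$, so that $\|z\|_p\le C$. The identity $z-\tau_hz=hS_h(G-M^2z)$ now gives $|z|^+_{M,p}\le C$.

The difference $y=v-z$ has spectrum in the same annulus and satisfies
\[
y_t=aD^2y+g,\qquad g=aD^2z+M^2z,\qquad\|g\|_p\le CM^2 .
\]
Fix $x_0\in\bR^d$. For $t\ge s$ let $\Phi(t,s,\xi)$ be the matrix solution of
\[
\partial_t\Phi=-\sum\xi^{\alpha+\beta}a_{\alpha\beta}(t,x_0)\,\Phi,\qquad\Phi(s,s,\xi)=\operatorname{Id}.
\]
By \eqref{ell}, its operator norm is at most $e^{-\mu|\xi|^2(t-s)}$. Differentiating in $\xi$ and using Duhamel's formula, we obtain by induction
\[
|\partial_\xi^k\Phi|\le C_k|\xi|^{-k}e^{-\mu|\xi|^2(t-s)/2}.
\]
Take $\zeta\in C_0^\infty(\bR^d\setminus\{0\})$ equal to one on $\{1/4\le|\xi|\le4\}$. The inverse Fourier transform $\cK(t,s,\cdot)$ of $\zeta(\xi/M)\Phi(t,s,\xi)$ satisfies, uniformly in $x_0$,
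\[
|\cK(t,s,x)|\le k(t-s,x):=Ce^{-cM^2(t-s)}M^d(1+M|x|)^{-d-2}.
\]
We write the equation as
\[
y_t-a(t,x_0)D^2y=g+\big(a(t,x)-a(t,x_0)\big)D^2y
\]
and integrate the derivative of $s\mapsto(\cK(t,s,\cdot)*y(s,\cdot))(x_0)$ over $(-\infty,t)$. By \eqref{a}, this yields
\[
|y(t,x_0)|\le\int_{-\infty}^t\int_{\bR^d}k(t-s,x_0-x)\Big(|g|+CM^{1-\delta}|x_0-x||D^2y|\Big)(s,x)\,dx\,ds .
\]
Since $x_0$ is arbitrary, Minkowski's inequality implies
\[
\|y\|_p\le CM^{-2}\|g\|_p+CM^{-2-\delta}\|D^2y\|_p\le C+CM^{-\delta}\|y\|_p .
\]
For large $M_0$ we can absorb the last term. Then $\|y\|_p\le C$, and the equation gives $\|y_t\|_p\le CM^2$. By \eqref{triv}, $|y|^+_{M,p}\le C$.
\end{proof}

We now fix $M_0$ and combine the lemma with Proposition \ref{prod}.

\begin{proposition}\label{gain}
Let $0\le s\le\rho$. Suppose that $v\in\cX^s_p$ vanishes for large negative $t$ and satisfies $v_t=\cL_Av+F$ in $\cH_T$. Suppose also that $F_M\in L_p$ and $|F_M|^-_{M,p}\le\Lambda M^{j-s^*}$ for $M\ge M_0$. Then
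\[
\|v\|_{\cX^{s^*}_p}\le C\big(\|v\|_{\cX^s_p}+\Lambda\big).
\]
\end{proposition}

\begin{proof}
Assume that $\|v\|_{\cX^s_p}+\Lambda\le1$. Only the frequencies $M\ge M_0$ need attention. Applying $\Delta_M$ to the equation, we get $\partial_tv_M=aD^2v_M+G$, where
\begin{multline*}
G=F_M+\sum D^\alpha\big[\Delta_M(A_{\alpha\beta}D^\beta v)-a_{\alpha\beta}D^\beta v_M\big]\\
+\sum\big[D^\alpha(a_{\alpha\beta}D^\beta v_M)-a_{\alpha\beta}D^{\alpha+\beta}v_M\big].
\end{multline*}
All terms belong to $L_p$ and have spectra in $\{M/4\le|\xi|\le4M\}$. By \eqref{prod1}, the first sum has $|\cdot|^-_{M,p}$ norm at most $CM^{j-s^*}$. In the second sum at least one derivative falls on $a$. By \eqref{a}, its $L_p$ norm is at most
\[
CM^{2-\delta}\|v_M\|_p\le CM^{2-\delta-m-s}\le CM^{j-s^*}.
\]
Lemma \ref{lin} now gives $|v_M|^+_{M,p}\le CM^{j-2-s^*}=CM^{-m-s^*}$, as required.
\end{proof}

\section{Proof of Theorem \ref{thm5}}\label{sec6}

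The following embedding converts the gain of Proposition \ref{gain} into a gain of integrability.

\begin{lemma}\label{emb}
If $1\le p\le q\le\infty$ and $\theta:=1/p-1/q\le\delta/(2d+4)$, then $\|f\|_q\le C\|f\|_{X^\delta_p}$.
\end{lemma}

\begin{proof}
Let $h_k=2^{-k}N^{-2}$. By Young's convolution inequality, $S_{h_k}P_{\le2N}$ maps $L_p$ to $L_q$ with norm at most $C(2^kN^{d+2})^\theta$. We have $f_N=P_{\le2N}f_N$ and
\[
f_N=S_{h_0}^2f_N+\sum_{k\ge0}(S_{h_{k+1}}+S_{h_k})(S_{h_{k+1}}-S_{h_k})f_N ,
\]
where $\|(S_{h_{k+1}}-S_{h_k})f_N\|_p\le2^{1-k\gamma}|f_N|^+_{N,p}$. Since $\theta<\gamma$, it follows that
\[
\|f_N\|_q\le CN^{(d+2)\theta}|f_N|^+_{N,p}\le CN^{-\delta/2}\|f\|_{X^\delta_p}.
\]
Now sum over $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5}]
Call the elements of $C_0^\infty((t_0,T]\times B)$ cut-offs. For a cut-off $\chi$, the Leibniz rule gives
\begin{equation}\label{loc}
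(\chi u)_t=\cL_A(\chi u)+F\qquad\text{in }\cH_T .
\end{equation}
Here $F$ is the sum of $\chi_tu$ and finitely many terms
\begin{equation}\label{terms}
D^{\alpha'}\big(A_{\alpha\beta}D^{\beta'}(\chi'u)\big),\qquad
|\alpha'|\le j,\quad|\beta'|\le m,\quad|\alpha'|+|\beta'|\le1,
\end{equation}
in which each $\chi'$ is a cut-off.

\emph{Step 1.} Suppose that $D^\beta(\chi u)\in L_p$ for all $|\beta|\le m$ and all cut-offs $\chi$. By \eqref{loc}, $(\chi u)_t$ is a sum of derivatives of order at most $j$ of functions in $L_p$. Hence $\|\partial_t\Delta_ND^\beta(\chi u)\|_p\le CN^2$ for $|\beta|\le m$. By \eqref{triv}, $\chi u\in\cX^0_p$ for all cut-offs.

\emph{Step 2.} Suppose that $\chi u\in\cX^s_p$ for all cut-offs, where $0\le s\le\rho$. We claim that $\chi u\in\cX^{s^*}_p$ for all cut-offs. Let $M\ge M_0$ and let $f$ be one of the terms \eqref{terms}. If $|\beta'|<m$, then $D^{\beta'}(\chi'u)\in X^{s+1}_p$, and \eqref{prod2} gives
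\[
|f_M|^-_{M,p}\le CM^{j-\min\{\rho,s+1\}}.
\]
If $|\beta'|=m$, then $|\alpha'|\le j-1$, and \eqref{prod2} gives $|f_M|^-_{M,p}\le CM^{j-1-s}$. Finally, $\|\Delta_M(\chi_tu)\|_p\le CM^{j-2-s}$. Thus $|F_M|^-_{M,p}\le CM^{j-s^*}$, and the claim follows from Proposition \ref{gain}.

\emph{Step 3.} The hypothesis of Step 1 holds for $p=1$. If it holds for some $p$, then Steps 1 and 2 show that $\chi u\in\cX^\delta_p$. By Lemma \ref{emb}, it then holds for the exponent $q$ given by
\[
\frac1q=\max\Big\{0,\ \frac1p-\frac{\delta}{2d+4}\Big\}.
\]
After finitely many repetitions we reach $p=\infty$, so that $\chi u\in\cX^0_\infty$. Finitely many further applications of Step 2 give $\chi u\in\cX^\rho_\infty$. At every stage the new norm is bounded by a constant times the previous norms for finitely many cut-offs. This proves the estimate.
\end{proof}

\section{Averaging along the path}\label{sec7}

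We now verify Assumption \ref{ass} for $A^w$. We fix a constant tensor $A^0$ satisfying \eqref{ell} and set $A^w=A^0$ for $t\le0$. Then $(A^w)_N=0$ for $t\le0$ and $N\ge2$.

\subsection{Fractional Brownian motion}
The next lemma follows the martingale argument of \cite{CG,GG1}.

\begin{lemma}\label{mart}
Let $w=\sigma B^H$ with $\sigma\neq0$, and let $f(t,x)$ be a nonrandom Borel function with $|f|\le1$. Let $N\ge2$ and $\ell=N^{-1/H}$. For $t_0\ge0$, $h>0$, and $x\in\bR^d$ put
\[
Z=\int_{t_0}^{t_0+h}f_N(t,x+w_t)\,dt .
\]
Then $\bP(|Z|\ge\lambda\sqrt{h\ell})\le Ce^{-c\lambda^2}$ for $\lambda>0$, where $C$ and $c$ depend only on $d,H,\sigma$.
\end{lemma}

\begin{proof}
Since $|Z|\le Ch$, we may assume that $h\ge\ell$. We use the representation of $B^H$ as a moving average of a two-sided Brownian motion \cite{MVN}, and denote by $(\cF_s)$ the filtration generated by the increments of the latter. For $t\ge s\ge0$, the vector $B^H_t-\bE[B^H_t|\cF_s]$ is independent of $\cF_s$ and is Gaussian with covariance $c_H(t-s)^{2H}\operatorname{Id}$, where $c_H>0$. Since $\|e^{r\Delta}\Delta_Ng\|_{L_\infty}\le Ce^{-crN^2}\|g\|_{L_\infty}$, we get
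\[
\big|\bE[f_N(t,x+w_t)\,|\,\cF_s]\big|\le C\exp\big(-c((t-s)/\ell)^{2H}\big).
\]
The integral of the right-hand side over $t\ge s$ is $C\ell$.

Consider the martingale $Z_k=\bE[Z|\cF_{t_0+k\ell}]$. In $Z_{k+1}-Z_k$ the times before $t_0+k\ell$ cancel. The next interval of length $\ell$ and the remaining times each contribute at most $C\ell$. Thus $|Z_0|\le C\ell$ and $|Z_{k+1}-Z_k|\le C\ell$. Since $Z_k=Z$ for $k=\lceil h/\ell\rceil$, the lemma follows from the Azuma--Hoeffding inequality, applied to the real and imaginary parts.
\end{proof}

\begin{proposition}\label{aver}
Let $w$ be as in Theorem \ref{thm1}, $T>0$, and $0<\rho<\kappa$. Suppose that either $A$ is periodic in $x$, or $A=A^0$ for $|x|\ge R$. Then almost surely $A^w$ satisfies Assumption \ref{ass} $(\gamma,\rho,E)$ for some $\gamma>1/2$ and some $E<\infty$.
\end{proposition}

\begin{proof}
Let $\ell=N^{-1/H}$. We claim that almost surely, for all large $N$,
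\begin{equation}\label{unif}
\Big|\int_IA_N(t,x+w_t)\,dt\Big|\le C\log N\,\min\{h,\sqrt{h\ell}\}
\end{equation}
for all $x\in\bR^d$ and all intervals $I\subset[0,T]$ of length $h\le1$.

This is obvious if $h\le\ell$, so let $h>\ell$. Consider first the intervals with endpoints in $\ell\mathbb Z$ and the points $x\in(\ell/N)\mathbb Z^d$ with $|x|\le2/\ell$. Their number is polynomial in $N$. Lemma \ref{mart} with $\lambda=\log N$ and the Borel--Cantelli lemma give \eqref{unif} for all of them. Moving the endpoints of $I$ to the grid changes the integral by at most $C\ell$. Moving $x$ to the grid changes it by at most $Ch\ell$, since $|DA_N|\le CN$. Hence \eqref{unif} holds for $|x|\le1/\ell$.

For large $N$ this covers all $x$ in the periodic case. In the other case, take $N$ so large that $1/\ell\ge2(R+\max_{[0,T]}|w|)$. The decay of the kernel of $\Delta_N$ then gives $|A_N(t,x+w_t)|\le C\ell$ for $|x|\ge1/\ell$. The claim is proved.

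Choose $\gamma\in(1/2,1)$ with $2\kappa(1-\gamma)>\rho$. By \eqref{unif},
\[
\|S_h(A^w)_N\|_\infty\le C\log N\,(\ell/h)^{1-\gamma}\qquad\text{for }h\le1 .
\]
Since $N^2\ell=N^{-2\kappa}$, we conclude that $|(A^w)_N|^-_{N,\infty}\le CN^{-\rho}$ for large $N$. The finitely many remaining $N$ are covered by increasing the constant.
\end{proof}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}
Let $A^{(R)}$ equal $A$ for $|x|<R$ and $A^0$ elsewhere. On a given bounded cylinder in $\{t>0\}$, we have $(A^{(R)})^w=A^w$ once $R$ is large enough. By Theorem \ref{thm5} and the embeddings in Section \ref{sec2}, it is therefore enough to check Assumption \ref{ass} for $(A^{(R)})^w$.

For Theorem \ref{thm1} we apply Proposition \ref{aver} with all positive integers $R,T$ and all rational $\rho\in(0,\kappa)$, and intersect the resulting events.

For Theorem \ref{thm2}, note that $f=A^{(R)}-A^0\in L_2(\bR^d)$. Let $N\ge2$ and let $I\subset[0,T]$ have length $h$. Fourier inversion, \eqref{irr}, and the Cauchy--Schwarz inequality give
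\[
\Big|\int_If_N(x+w_t)\,dt\Big|\le Ch^{1/2}N^{-r}\|\widehat{f_N}\|_{L_1}\le Ch^{1/2}N^{d/2-r}.
\]
Combining this with the trivial bound $Ch$, we get $\|S_h(f^w)_N\|_\infty\le C(N^{d-2r}/h)^{1-\gamma}$. Hence
\[
|(f^w)_N|^-_{N,\infty}\le CN^{-2(1-\gamma)(r-1-d/2)},
\]
and it remains to take $\gamma$ close to $1/2$. \qed

\subsection{Proof of Theorem \ref{thm3}}
We work on the event where Proposition \ref{aver} holds for all integer $T$ and rational $\rho\in(0,\kappa)$, and we fix $T$ and such a $\rho$. All spaces are now periodic.

\emph{A priori estimate.} Let $v\in\cX^\rho_\infty$ solve \eqref{cauchy} and vanish for $t\le0$. Denote by $Y(t)$ its $\cX^\rho_\infty$ norm on $\cH_t$, and by $\Lambda$ the $\cX^\rho_\infty$ norm of $u_0$. We show that
\begin{equation}\label{apr}
Y(T)\le C\Lambda .
\end{equation}
Multiplication by $1_{t>0}$ does not increase $|\cdot|^-_{M,\infty}$. Hence by \eqref{prod2} the free term $F$ in \eqref{cauchy} satisfies $|F_M|^-_{M,\infty}\le C\Lambda M^{j-\rho}$. We apply Proposition \ref{gain} on $\cH_t$ with $s=\rho-\delta$, and split the $\cX^{\rho-\delta}_\infty$ norm at a frequency $N_0$. This gives
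\[
Y(t)\le C\Lambda+CN_0^{-\delta}Y(t)+C(N_0)\max_{N\le N_0}|v_N|^+_{N,\infty},
\]
where the last norm is also taken on $\cH_t$. Fix $N_0$ so that the second term can be absorbed.

For $N\le N_0$, the equation shows that $|\partial_tv_N(t',\cdot)|\le C(Y(t')+\Lambda)$ for almost every $t'>0$. With $q=1/(1-\gamma)$, H\"older's inequality yields
\[
|v_N|^+_{N,\infty}\le C\|Y+\Lambda\|_{L_q(0,t)} .
\]
Therefore $Y(t)^q\le C\Lambda^q+C\int_0^tY^q\,dt'$, and Gronwall's inequality proves \eqref{apr}.

\emph{Existence.} Let $A^\varepsilon$ be the mollification of $A$ in $x$ with a smooth nonnegative kernel. Then $(A^\varepsilon)^w$ satisfies Assumption \ref{ass} with the same constants as $A^w$. Its derivatives in $x$ are bounded, so G\aa rding's inequality holds for each fixed $\varepsilon$. The Galerkin method gives a solution $v^\varepsilon$ of the corresponding problem \eqref{cauchy}, all of whose $x$-derivatives are bounded and Lipschitz in $t$. By \eqref{apr}, the $v^\varepsilon$ are bounded in $\cX^\rho_\infty$ uniformly in $\varepsilon$. Along a subsequence, $D^\beta v^\varepsilon$ converges uniformly for $|\beta|\le m$. Since $(A^\varepsilon)^w\to A^w$ boundedly almost everywhere, the limit lies in $\cX^\rho_\infty$ and solves \eqref{cauchy}.

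\emph{Uniqueness.} The difference $v$ of two solutions, extended by zero for $t<0$, satisfies $v_t=\cL_{A^w}v$ in $\cH_T$. The proof of Theorem \ref{thm5}, with $\chi\equiv1$ and $F=0$, shows that $v\in\cX^\rho_\infty$. Then \eqref{apr} with $u_0=0$ gives $v=0$. Uniqueness also implies that the whole family $v^\varepsilon$ converges. \qed

\section{Sharpness of the exponent}\label{sec8}

Let $d=1$ and $\kappa_+=\max\{\kappa,0\}$. For $t_0>0$ and $M=4^k$, $k\ge1$, set
\[
Y_M(t_0)=M^2\Big|\int_{t_0}^{t_0+M^{-2}}e^{iMw_t}\,dt\Big| .
\]

\begin{lemma}\label{lower}
There is $c>0$ such that, for every $t_0>0$, almost surely $Y_M(t_0)\ge cM^{-\kappa_+}$ for infinitely many $M$.
\end{lemma}

\begin{proof}
A direct computation gives
\begin{align*}
\bE Y_M^2&=2M^4\int_0^{M^{-2}}(M^{-2}-r)\,e^{-\sigma^2M^2r^{2H}/2}\,dr\\
&\ge cM^2\min\{M^{-2},M^{-1/H}\}=cM^{-2\kappa_+}.
\end{align*}
We also have $\bE Y_M^4\le CM^{-4\kappa_+}$. For $H\ge1/2$ this holds because $Y_M\le1$. For $H<1/2$ it follows from Lemma \ref{mart} with $f=f_M=e^{iMx}$.

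By the Paley--Zygmund inequality, the events $\{Y_M\ge cM^{-\kappa_+}\}$ have probabilities bounded away from zero for a suitable $c>0$. So with positive probability infinitely many of them occur. This last event belongs to the germ $\sigma$-field at $t=0$ of the fractional Brownian motion $B^H_{t_0+t}-B^H_{t_0}$. By the Volterra representation \cite{DU}, a fractional Brownian motion on $[0,1]$ is adapted to the filtration of a standard Brownian motion. Blumenthal's zero-one law completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
We work on the event where Lemma \ref{lower} holds for all rational $t_0>0$. Suppose that $U\in L_\infty(I;C^s(\bT))$ is a solution with $s>\kappa_+$. Its Fourier coefficients satisfy
\[
\partial_t\widehat U(t,l)=-l^2\,\widehat{A^wU}(t,l),\qquad
|\widehat U(t,l)|\le C|l|^{-s}\quad\text{for }l\ne0 .
\]
In particular, the mean $\bar U=\widehat U(t,0)$ is constant. We have $A^w=\sum_lc_le^{il(x+w_t)}$, where $l$ runs over $0,\pm4,\pm4^2,\dots$ and $\sum|c_l|\le2$. Let $M=4^k$. Then $c_M=1/(8k^2)$, and $|M-l|\ge3M/4$ for every other $l$ in this set. Consequently
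\[
\Big|M^{-2}\partial_t\widehat U(t,M)+\frac{\bar U}{8k^2}\,e^{iMw_t}\Big|\le CM^{-s}.
\]
Take a rational $t_0\in I$ and integrate over $(t_0,t_0+M^{-2})$. For all large $k$ we obtain
\[
|\bar U|\,Y_M(t_0)\le Ck^2M^{-s}.
\]
Since $s>\kappa_+$, Lemma \ref{lower} forces $\bar U=0$.
\end{proof}

\end{document}
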